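\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\K{\mathbb K}\def\F{\mathbb F}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cO{\mathcal O}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\GW}{GW}\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\PD}{PD}\newcommand{\pt}{\mathrm{pt}}

\title{Symplectic recognition of quadrics and scrolls via lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed integral symplectic manifolds of dimension $2n\ge 6$ in which the pseudo-holomorphic lines through a generic point sweep out a non-zero divisor class. We prove that such a manifold either is simply connected with the rational homotopy type and quantum cohomology of the quadric $Q_n$, or has the rational cohomology ring of a $\CP^{n-1}$-bundle over a surface. This gives a symplectic version of the Kobayashi--Ochiai theorem for strongly uniruled manifolds of index $n$, and a recognition of quadrics by conics through three points. When the curve counts are $\pm1$, we determine the homotopy type of scrolls of positive genus and the diffeomorphism type of six-dimensional quadrics. The proofs rest on a Leibniz rule for the universal family of lines.
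\end{abstract}
\maketitle

\section{Introduction}

Projective manifolds that carry many lines are rare. An $n$-fold contains at most a $(2n-2)$-dimensional family of lines, with equality only for $\CP^n$. By a theorem of B.~Segre \cite{Seg,Rog}, a family of dimension $2n-3$ occurs only for the quadric $Q_n$ and for scrolls over curves. The same list arises from the canonical class. Kobayashi and Ochiai \cite{KO} showed that Fano manifolds of index $n+1$ and $n$ are $\CP^n$ and $Q_n$, and the scrolls join them in the adjunction theory of Fujita \cite{Fuj} and Ionescu \cite{Ion}. For the characterization of $Q_n$ by the pseudo-index, see \cite{Miy,DH}.

It is natural to ask how much of this classification survives without an integrable complex structure. In real dimension $4$, the answer is McDuff's theorem on rational and ruled manifolds \cite{McD}. In higher dimensions, versions of the Kobayashi--Ochiai theorem have been studied in the presence of a circle action with isolated fixed points \cite{Sab,Cha}. Without symmetry, Zhou \cite{Zho} recently treated the first entry of the list: a non-zero count of lines through two points forces the rational homotopy type of $\CP^n$. That criterion and its variant with tangency constraints recognize only $\CP^n$. In this paper we treat the other two entries.

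\subsection{Recognition criteria}
Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension $2n\ge 6$, and $[\omega]$ is integral. Curve classes are taken in $H_2(X;\Q)$. We write $\GW_{X,B}$ for the genus zero Gromov--Witten invariants in the class $B$, with homology classes inserted through Poincar\'e duality. A \emph{line class} is a class $B$ with $\omega(B)=1$.

\begin{thmx}\label{thm:A}
Assume there are a line class $B$ and a class $S\in H_2(X;\Z)$ with
\[\GW_{X,B}(\pt,S)\ne 0 .\]
Then $b_2(X)\in\{1,2\}$, and the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} If $b_2(X)=1$, then $X$ is simply connected and rationally homotopy equivalent to $Q_n$, and $c_1(X)=n[\omega]$. After rescaling the Novikov variable, $\QH^*(X;\Q)\cong\QH^*(Q_n;\Q)$. The number $\nu=\GW_{X,B}(\pt,B)$ is a non-zero integer, and $H_*(X;\Z)$ has no $\ell$-torsion for primes $\ell\nmid 2\nu$.
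\item\label{A2} If $b_2(X)=2$, then $H^*(X;\Q)\cong H^*(\Sigma\times \CP^{n-1};\Q)$ as a ring, for a closed oriented surface $\Sigma$.
\item\label{A3} If $\omega(S)=0$ and $\GW_{X,B}(\pt,S)=\pm1$, then $b_2(X)=2$ and $\pi_1(X)\cong\pi_1(\Sigma)$. Moreover, $X$ has the integral cohomology ring of $\mathbb P(E)$ for a complex vector bundle $E\to\Sigma$ of rank $n$. If $\Sigma$ has positive genus, $X$ is homotopy equivalent to $\mathbb P(E)$.
\end{enumerate}
\end{thmx}

The hypothesis forces $c_1(B)=n$, so the lines form a family of complex dimension $2n-3$, as in Segre's theorem. No monotonicity is assumed. Both alternatives occur: the lines through a point sweep out a hyperplane section in $Q_n$ and a fiber in $\mathbb P(E)$.

Recall that $X$ is \emph{strongly uniruled} if $\GW_{X,A}(\pt,a,b)\neq0$ for some $A\ne0$ and some cohomology classes $a,b$. Fano manifolds have this property by the work of Koll\'ar and Ruan, see \cite[\S 3.1]{LR}. Under this assumption we obtain the index $n$ case of the Kobayashi--Ochiai theorem.

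\begin{thmx}\label{thm:B}
If $c_1(X)=n[\omega]$ in $H^2(X;\Q)$ and $X$ is strongly uniruled, then the hypothesis of Theorem~\ref{thm:A} holds. In particular, if $b_2(X)\neq 2$, then $X$ is simply connected and has the rational homotopy type and the quantum cohomology of $Q_n$.
\end{thmx}

Conics separate quadrics from scrolls, with no assumption on $c_1$ or $b_2$.

\begin{thmx}\label{thm:C}
Assume there is a class $A$ with
\[\omega(A)=2,\qquad \GW_{X,A}(\pt,\pt,\pt)\ne0 .\]
Then the hypothesis of Theorem~\ref{thm:A} holds for $B=A/2$, and $b_2(X)=1$. Thus $X$ is as in \ref{A1}. Moreover, $\GW_{X,A}(\pt,\pt,\pt)=\nu^2$.
\end{thmx}

\subsection{Dimension six}
For $n=3$ we also determine the degree and the Chern classes, and hence the smooth structure.

\begin{thmx}\label{thm:D}
Let $n=3$ and let $X$ be as in \ref{A1}. Then $\int_X\omega^3=2$ and $\int_Xc_1c_2=24$. The manifold $X$ is diffeomorphic to $Q_3$ if and only if $H_2(X;\Z)$ is torsion-free. This is the case if $\nu=\pm1$, that is, if the count of conics through three points is $1$.
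\end{thmx}

These results fall short of the algebraic ones in three respects. We do not know whether strong uniruledness follows from $c_1(X)=n[\omega]$. We cannot exclude the alternative \ref{A2} in Theorem~\ref{thm:B}, although it does not occur for Fano manifolds. Finally, we prove nothing about the symplectomorphism type, or about $2$-torsion in \ref{A1} when $n\ge 4$ beyond $H_2$.

The main tool is a Leibniz rule for integration over the fibers of the universal line. Its consequences in $X$ are the WDVV equations \cite{KM} for an indecomposable class, in a form close to the divisor relations of Lee and Pandharipande \cite{LP}. We prove the rule directly because we need finite and local coefficients. For scrolls we lift the lines to the prequantization circle bundle. This device is due to Zhou, see \cite[\S 3]{Zho}, where a finite-dimensional version is also sketched. Lifting spheres to covers in order to bound $\pi_1$ goes back to Pieloch \cite{Pie} and is used in \cite{Zho} as well. Two steps use invariants of higher genus, through theorems of Dubrovin--Zhang \cite{DZ} and Teleman \cite{Tel}.

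\subsection*{Organization of the paper}
In \S\ref{s:lines} we establish the Leibniz rules. The rational cohomology is computed in \S\ref{s:coh}. We prove Theorem~\ref{thm:A} in \S\ref{s:A}, Theorems~\ref{thm:B} and \ref{thm:C} in \S\ref{s:BC}, and Theorem~\ref{thm:D} in \S\ref{s:D}.

\section{The universal family of lines}\label{s:lines}

Fix an integral lift $h\in H^2(X;\Z)$ of $[\omega]$. Let $P\in H^{2n}(X;\Z)$ be the class of a point, and write $h^n=dP$, so that $d>0$.

\subsection{The Leibniz rule}
Let $B$ be a line class. Every non-constant $J$-holomorphic sphere has area at least $1$, so spheres in the class $B$ are simple and cannot bubble. For a generic compatible $J$, the space $\cM$ of unparametrized $J$-spheres in the class $B$ is therefore a closed oriented manifold of dimension $2n+2c_1(B)-6$, see \cite[Chapters 3, 5 and 7]{MS}. Let $p\colon U\to\cM$ be the universal $S^2$-bundle and $e\colon U\to X$ the evaluation map. Then
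\[\GW_{X,B}(a_1,\dots,a_k)=\int_{\cM}p_!e^*a_1\cdots p_!e^*a_k .\]
We put $\delta a=p^*p_!e^*a\in H^{*-2}(U)$ and usually omit $e^*$ from the notation. Thus $\delta$ vanishes on $H^0$ and $H^1$, we have $\delta h=1$, and $\delta D=D(B)$ for $D\in H^2(X;\Q)$.

\begin{proposition}\label{prop:leibniz}
There is a class $\lambda\in H^2(U;\Z)$ such that, with coefficients in any commutative ring,
\begin{equation}\label{eq:leibniz}
\delta(ab)=\delta a\cdot b+a\cdot\delta b+\lambda\cdot\delta a\cdot\delta b .
\end{equation}
\end{proposition}
\begin{proof}
Let $r_1,r_2\colon U\times_{\cM}U\to U$ be the projections. Then $r_1$ is an oriented $S^2$-bundle, with the diagonal as a section. The class $u=r_2^*h-r_1^*h$ restricts to the generator on each fiber and vanishes on the diagonal. By the Leray--Hirsch theorem, a class $w$ that vanishes on the diagonal equals $u\cdot r_1^*(r_{1!}w)$. Since $r_{1!}r_2^*=p^*p_!$, this gives
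\begin{equation}\label{eq:LH}
r_2^*a=r_1^*a+u\cdot r_1^*\delta a,\qquad u^2=u\cdot r_1^*\lambda ,
\end{equation}
where $\lambda=r_{1!}(u^2)$. Now compare the coefficients of $u$ in $r_2^*(ab)=r_2^*a\cdot r_2^*b$.
\end{proof}

Let $\cL$ be a local system on $X$. The fibers of $p$ are simply connected, so $e^*\cL$ is pulled back from $\cM$. Hence $\delta$ is also defined on $H^*(X;\cL)$, naturally in $\cL$.

We now define
\[\varphi(a,b)=e_!(\delta a\cdot\delta b),\qquad T(a)=\varphi(P,a),\qquad V=T(h),\]
adding the subscript $B$ when several line classes are present. The product $\varphi$ lowers the total degree by $2c_1(B)$, and $\int_X\varphi(a,b)c=\GW_{X,B}(a,b,c)$. The class $V$ has degree $2n+2-2c_1(B)$, and it is the class swept out by the lines through a point.

\begin{corollary}\label{cor:identities}
For all $a,b,c$ we have
\begin{equation}\label{eq:cocycle}
a\,\varphi(b,c)+\varphi(a,bc)=\varphi(ab,c)+\varphi(a,b)\,c .
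\end{equation}
If $a$ has positive degree, then
\begin{equation}\label{eq:T}
T(ab)=T(a)\,b-P\,\varphi(a,b).
\end{equation}
If $a$ and $b$ have positive degree and $ha=0$, then $T(ab)=0$ with coefficients in any field.
\end{corollary}
\begin{proof}
By \eqref{eq:leibniz} and the projection formula, both sides of \eqref{eq:cocycle} equal
\[e_!\big(a\,\delta b\,\delta c+\delta a\,b\,\delta c+\delta a\,\delta b\,c+\lambda\,\delta a\,\delta b\,\delta c\big).\]
Applying \eqref{eq:cocycle} to $(P,a,b)$ gives \eqref{eq:T}, as $Pa=0$. For the last claim, \eqref{eq:leibniz} gives $P\,\delta(ab)=P\lambda\,\delta a\,\delta b$ and $P\lambda\,\delta a=P\,\delta(ha)=0$ in $H^*(U)$. Hence
\[\int_XT(ab)\,c=\int_XP\,\varphi(ab,c)=\int_UP\,\delta(ab)\,\delta c=0\]
for every $c$.
\end{proof}

Until \S\ref{s:BC} we assume that $c_1(B)=n$. Then $T$ preserves degrees and $V\in H^2(X;\Z)$. If $\deg a+\deg b=2n$, then $\varphi(a,b)\in H^0$ is the number $\int_XT(a)b$. In particular $\varphi(h,y)=\int_XVy$ for $y\in H^{2n-2}$, and
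\[\GW_{X,B}(\pt,S)=V(S).\]
So the hypothesis of Theorem~\ref{thm:A} says exactly that $V\neq0$ in $H^2(X;\Q)$. For $y\in H^{2n-2}$, equation \eqref{eq:cocycle} applied to $(y,h,a)$ reads
\begin{equation}\label{eq:key}
y\,\varphi(h,a)+\varphi(y,ha)=\Big(\int_Xhy\Big)T(a)+\Big(\int_XVy\Big)a .
\end{equation}

\subsection{Lifting lines to the circle bundle}
Let $\rho\colon Y\to X$ be the circle bundle with Euler class $h$. It is a closed oriented manifold of dimension $2n+1$.

\begin{proposition}\label{prop:Y}
Let $S\in H_2(X;\Z)$ satisfy $\omega(S)=0$, and put $m=V(S)$. There is a class $x\in H^{2n-1}(Y;\Z)$ with the following property. If $\cL$ is a local system on $Y$ on which $m$ acts invertibly, then
\begin{enumerate}
\item $H^j(Y;\cL)=0$ for $3\le j\le 2n-2$;
\item the product with $x$ is an isomorphism $H^j(Y;\cL)\to H^{j+2n-1}(Y;\cL)$ for $j=0,1,2$.
\end{enumerate}
\end{proposition}
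\begin{proof}
Since $h\cdot\PD(S)=0$, the Gysin sequence provides $x$ with $\rho_!x=\PD(S)$. Let $\widehat U=e^*Y$, with its maps $\hat e\colon\widehat U\to Y$ and $\hat p\colon \widehat U\to\cM$. As $h$ has degree one on each line, $\hat p$ is an oriented $S^3$-bundle. The circle acts freely on its fibers.

Let $r_1,r_2\colon\widehat U\times_{\cM}\widehat U\to\widehat U$ be the projections. Let $\hat u$ be the class of degree $3$ dual to the section $\{(v,-v)\}$ of $r_1$. It restricts to a generator on each fiber and vanishes on the diagonal. Also $\hat u^2=0$, because this section is isotopic to the disjoint section $\{(v,iv)\}$. The system $\hat e^*\cL$ is pulled back from $\cM$. As in \eqref{eq:LH}, for $a\in H^*(Y;\cL)$ we can therefore write
\[r_2^*a=r_1^*a+\hat u\cdot r_1^*\hat\delta a,\qquad \hat\delta a=\pm\hat p^*\hat p_!\hat e^*a .\]
The classes $x$ and $\hat u$ have odd degree and $\hat u^2=0$, so $\hat\delta(xa)=\hat\delta x\cdot a-x\cdot\hat\delta a$.

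The map $\hat e$ has even relative dimension $2n-4$. Thus $\sigma=\hat e_!\hat\delta$ has degree $-(2n-1)$, and the projection formula gives
\[\sigma(xa)+x\,\sigma(a)=\sigma(x)\,a .\]
A regular fiber of $\hat e$ is identified with a regular fiber of $e$, and $\hat p_!\hat e^*x=\pm p_!e^*\PD(S)$. Hence $\sigma(x)=\pm\varphi(h,\PD(S))=\pm m$.

Finally, $xa=0$ if $\deg a\ge3$, and $\sigma(a)=0$ if $\deg a\le 2n-2$. This proves (1), and shows that $\pm m^{-1}\sigma$ is inverse to the map in (2).
\end{proof}

\section{Detecting the cohomology from lines}\label{s:coh}

We assume the hypothesis of Theorem~\ref{thm:A}. We say that $B$ is of \emph{quadric type} if $V$ is a multiple of $h$ in $H^2(X;\Q)$, and of \emph{scroll type} otherwise.

\subsection{Quadric type}
We work over a field $\K$, since finite fields will be needed later.

\begin{proposition}\label{prop:quadric}
Assume that $V=\nu h$ in $H^2(X;\K)$ with $0\ne\nu\in\K$.
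\begin{enumerate}
\item $T$ is injective on $H^1(X;\K)$ and on $H^2(X;\K)$. In particular $H^1(X;\K)=0$.
\item If $\operatorname{char}\K\ne2$, then $h^n\neq0$ and
\[H^*(X;\K)=\K[h]/(h^{n+1})\oplus N,\qquad hN=0 .\]
Here either $N=0$, or $n$ is even and $N=\K t$ with $\deg t=n$ and $t^2\ne0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $y\in H^{2n-2}(X;\K)$ be Poincar\'e dual to a line, so that $hy=P$. Then \eqref{eq:key} becomes
\begin{equation}\label{eq:key2}
y\,\varphi(h,a)+\varphi(y,ha)=T(a)+\nu a .
\end{equation}
By \eqref{eq:T}, we also have
\begin{equation}\label{eq:plus}
T(ha)=\nu\,ha\qquad\text{whenever }\deg(ha)<2n .
\end{equation}

(1) Let $a$ have degree $1$ or $2$, with $T(a)=0$. As $n\ge3$, we have $\varphi(h,a)=0$ for degree reasons. By \eqref{eq:plus} and \eqref{eq:T}, $\nu ha=T(ah)=T(a)h=0$. Then \eqref{eq:key2} gives $\nu a=0$. Since $\delta$, and hence $T$, vanishes on $H^1$, we get $H^1=0$.

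(2) Let $N$ be the kernel of multiplication by $h$ on $\bigoplus_{0<j<2n}H^j$. Let $a\in N$ have degree $j$. If $j<2n-2$, then $\varphi(h,a)=0$ for degree reasons. If $j=2n-2$, then $\varphi(h,a)=\nu\int_X ha=0$. Also $H^{2n-1}=0$ by (1). So \eqref{eq:key2} gives
\begin{equation}\label{eq:minus}
T(a)=-\nu a\qquad\text{for all }a\in N .
\end{equation}

Comparing \eqref{eq:plus} and \eqref{eq:minus}, we see that $N\cap hH^*=0$. That is, multiplication by $h$ is injective on the part of $hH^*$ of degree less than $2n$. Multiplying repeatedly by $h$, we embed each odd graded piece of $hH^*$ in $H^{2n+1}=0$, and each even one in $H^{2n}=\K$. Since $h\ne0$, it follows that $h^n\ne0$ and that $hH^*$ is spanned by $h,\dots,h^n$. Therefore $H^*=\K[h]/(h^{n+1})\oplus N$, and the Poincar\'e pairing is non-degenerate on $N$.

Next, let $a\in N$ and let $b$ have positive degree, with $\deg(ab)<2n$. Then $ab\in N$, and $T(ab)=0$ by Corollary~\ref{cor:identities}. By \eqref{eq:minus}, $ab=0$. Thus
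\begin{equation}\label{eq:N}
N\cdot H^{>0}\subset\K P .
\end{equation}

Suppose that $N\neq0$, and choose homogeneous $a,b\in N$ with $ab=P$. Then $\varphi(a,b)=\int_XT(a)b=-\nu$. For homogeneous $c\in N$, equation \eqref{eq:cocycle} gives
\[a\,\varphi(b,c)+\varphi(a,bc)=T(c)-\nu c=-2\nu c .\]
The first term on the left has degree $\deg c<2n$. By \eqref{eq:N} it vanishes unless $\varphi(b,c)\in H^0$, so it lies in $\K a$. The second term lies in $\K\,T(a)=\K a$, because $bc\in\K P$. Hence $N=\K a$. In particular $b\in\K a$, so $\deg a=n$ and $a^2\ne0$. This forces $n$ to be even.
\end{proof}

For $B$ of quadric type we may take $\K=\Q$ and $\nu=V(B)$. Since $n\ge3$, we conclude that $b_2(X)=1$. As $c_1(B)=n$, it follows that $c_1(X)=nh$ rationally.

\subsection{Scroll type}

\begin{proposition}\label{prop:scroll}
If $B$ is of scroll type, then $H^*(X;\Q)\cong H^*(\Sigma\times\CP^{n-1};\Q)$ for a closed oriented surface $\Sigma$. Moreover, $V^2=0$, and every class in $H^2(X;\Q)$ of square zero is a multiple of $V$.
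\end{proposition}
\begin{proof}
We use rational coefficients. Choose $S\in H_2(X;\Z)$ with $\omega(S)=0$ and $V(S)\ne0$. By Proposition~\ref{prop:Y} and the Gysin sequence, the map $h\colon H^j(X)\to H^{j+2}(X)$ is
\begin{equation}\label{eq:gysin}
\text{surjective for }1\le j\le 2n-4,\qquad\text{injective for }2\le j\le 2n-3 .
\end{equation}
In addition, $H^2(Y)\cong H^{2n+1}(Y)=\Q$. The space $H^2(Y)$ contains $H^2(X)/\Q h$, in which $V$ is non-zero. So $b_2(X)=2$, and $h$ is injective on $H^1(X)$. By duality, $h$ is surjective for $j=2n-3$. Thus $h$ is an isomorphism for all $1\le j\le 2n-3$.

Take $y=\PD(S)$ in \eqref{eq:key}. If $\delta a=0$, we obtain $\varphi(y,ha)=V(S)\,a$. Hence
\begin{equation}\label{eq:star}
\delta a=0\ \text{ and }\ \delta(ha)=0\quad\Longrightarrow\quad a=0 .
\end{equation}
Note also that $\ker\delta$ is a subring, by \eqref{eq:leibniz}.

Let $F$ span the line $\{D\in H^2:D(B)=0\}=H^2\cap\ker\delta$. By \eqref{eq:T}, we have $VF=T(hF)=T(F)h=0$. Write $V=\alpha h+\gamma F$ with $\gamma\ne0$. Then $h\cdot\alpha F=-\gamma F^2\in\ker\delta$, and \eqref{eq:star} gives $\alpha=0$. Hence $V=\gamma F$ and $F^2=0$.

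Let $a,b\in H^1\subset\ker\delta$. Then $ab\in\Q F$. We can write $aF=ha'$ with $a'\in H^1$, and \eqref{eq:star} gives $a'=0$. So $C=\Q\oplus H^1\oplus\Q F$ is a subring.

The class $h^{n-2}F$ is non-zero and is annihilated by $F$, so $h^{n-1}F\ne0$ by Poincar\'e duality. Therefore $H^*(X)$ is a free $C$-module with basis $1,h,\dots,h^{n-1}$. Poincar\'e duality also shows that $H^1\times H^1\to\Q F$ is non-degenerate, so $C\cong H^*(\Sigma)$. Subtracting a multiple of $F$ from $h$ gives a class with vanishing $n$-th power, and this yields the ring isomorphism. The last assertion follows because $h^2$ and $hF$ are linearly independent.
\end{proof}

In particular, $B$ is of quadric type if $b_2(X)=1$ and of scroll type if $b_2(X)=2$, and no other value of $b_2(X)$ occurs. This proves \ref{A2}.

\section{Proof of Theorem \ref{thm:A}}\label{s:A}

\subsection{The fundamental group}
Write $G=\pi_1(X)$.

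\begin{lemma}\label{lem:finite}
If $G$ is finite, then it is trivial.
\end{lemma}
\begin{proof}
Let $\widetilde X$ be the universal cover, with the pullbacks of $\omega$ and $J$. Every line has $|G|$ lifts, and these are regular and have area $1$. Insert the pullbacks of $P$ and $\PD(S)$, and sum over the classes of the lifts. The result is $|G|\cdot\GW_{X,B}(\pt,S)\ne0$. So $\widetilde X$ satisfies the hypothesis of Theorem~\ref{thm:A}.

Both $X$ and $\widetilde X$ have $b_1=0$. By \S\ref{s:coh}, their Euler characteristics lie in $\{n+1,n+2,2n\}$. Since $\chi(\widetilde X)=|G|\chi(X)$, we get $|G|=1$.
\end{proof}

\begin{proposition}\label{prop:pi1}
If $B$ is of quadric type, then $X$ is simply connected.
\end{proposition}
\begin{proof}
The operator $R=e_!\delta\colon H^j(X;\cL)\to H^{j+2-2n}(X;\cL)$ is natural in the local system $\cL$. For $\cL=\Q$ it is $\varphi(h,\cdot)$. The augmentation $\Q[G]\to\Q$ induces an isomorphism on $H^{2n}\cong H_0$. Let $\widetilde P\in H^{2n}(X;\Q[G])$ correspond to $P$. Then
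\[R\big(h^{n-2}R(\widetilde P)\big)\in H^0(X;\Q[G])\]
is mapped to $\varphi(h,h^{n-2}V)=\nu^2d\neq0$. So $\Q[G]$ contains a non-zero $G$-invariant element, which means that $G$ is finite. Now apply Lemma~\ref{lem:finite}.
\end{proof}

\subsection{Proof of \ref{A1}}
By Proposition~\ref{prop:pi1}, $H^2(X;\Z)$ is torsion-free. It has rank one and $h(B)=1$, so $H^2(X;\Z)=\Z h$. Thus $c_1(X)=nh$ and $V=\nu h$ integrally, with $\nu=\GW_{X,B}(\pt,B)\in\Z\setminus\{0\}$.

For a prime $\ell\nmid2\nu$, Proposition~\ref{prop:quadric} gives $\dim H^*(X;\F_\ell)\le n+2$. On the other hand $\dim H^*(X;\Q)\ge n+1$, and $\ell$-torsion would make these dimensions differ by at least $2$. So there is no $\ell$-torsion.

We next compute the quantum product $*$. Let $q$ be the Novikov variable of $B$, which has degree $2n$. Products of total degree less than $2n$ are classical. Therefore
\begin{equation}\label{eq:QH}
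h^{*n}=dP+d\nu q,\qquad P*h=\nu qh,\qquad h^{*(n+1)}=2d\nu\,qh .
\end{equation}
If $N=\Q t$, then by \eqref{eq:minus} we also have
\begin{equation}\label{eq:QHt}
h*t=0,\qquad t*t=\Big(\int_Xt^2\Big)(P-\nu q).
\end{equation}

It remains to see that $t$ exists for every even $n$, and to determine its square. For existence we use genus one. The Gromov--Witten classes of $X$ satisfy the Kontsevich--Manin axioms in all genera \cite{RT,FO}. In particular, the genus one potential $\mathcal G$ satisfies Getzler's equation \cite{Get}. Dubrovin and Zhang \cite{DZ} solved this equation near any semisimple point of a Frobenius manifold. They showed that the derivative of the solution along the Euler field $\mathcal E$ is
\[\mathcal E(\mathcal G)=-\frac14\sum_i\mu_i^2+\frac{rn}{48}.\]
Here $r$ is the rank of the Frobenius manifold, $n$ is its charge, and the $\mu_i$ are the eigenvalues of its grading operator. The computation is algebraic in the Taylor coefficients at the semisimple point, so it applies to formal potentials.

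In our situation $r=\chi(X)$, and $\mu_i=(\deg a_i-n)/2$ for a homogeneous basis $a_i$ of $H^*(X;\Q)$. The dimension and divisor axioms, with the contribution of constant maps, give $\mathcal E(\mathcal G)=-\frac1{24}\int_Xc_1c_{n-1}$.

Suppose that $N=0$. By \eqref{eq:QH}, the quantum cohomology at $q=1$ is $\C[h]/\big(h(h^n-2d\nu)\big)$, which is semisimple. We have $r=n+1$ and $\sum\mu_i^2=n(n+1)(n+2)/12$. Hence
\begin{equation}\label{eq:LW}
\int_Xc_1c_{n-1}=\frac{n(n+1)^2}{2},\qquad\text{that is,}\qquad \int_Xh\,c_{n-1}=\frac{(n+1)^2}{2}.
\end{equation}
The last number is an integer, so $n$ is odd. We conclude that $N=\Q t$ precisely when $n$ is even.

Let $n$ be even. The intersection form on $H^n(X;\Z)$ modulo torsion is unimodular, and $h^{n/2},t$ is an orthogonal basis over $\Q$. So $d\int_Xt^2$ is a rational square up to sign. After rescaling $t$, we have $t^2=\varepsilon h^n$ with $\varepsilon=\pm1$, and the signature of $X$ is $1+\varepsilon$.

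A closed almost complex manifold of even complex dimension $n$ satisfies Hirzebruch's congruence $\chi\equiv(-1)^{n/2}\operatorname{sign}\pmod 4$. Indeed, its $\chi_y$-genus is a palindromic integer polynomial of degree at most $n$, whose values at $y=-1$ and $y=1$ are $\chi$ and the signature. Since $\chi(X)=n+2$, we get $\varepsilon=(-1)^{n/2}$. Thus
\[H^*(X;\Q)=\begin{cases}\Q[h]/(h^{n+1})& n\text{ odd},\\ \Q[h,t]/\big(ht,\ t^2-(-1)^{n/2}h^n\big)& n\text{ even}.\end{cases}\]
By \eqref{eq:QH} and \eqref{eq:QHt}, the quantum relations are $h^{*(n+1)}=2d\nu qh$ for odd $n$, and
\[h*t=0,\qquad t*t=(-1)^{n/2}(h^{*n}-2d\nu q)\]
for even $n$. All of this applies to $Q_n$ itself, with $d=2$ and $\nu=1$. Hence $X$ and $Q_n$ have the same rational cohomology ring, and the same quantum cohomology after rescaling $q$.

This ring is the quotient of a polynomial ring on even generators by a regular sequence. The Koszul complex of that sequence is then a Sullivan model for both $X$ and $Q_n$. As both spaces are simply connected, they are rationally homotopy equivalent. \qed

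\subsection{Proof of \ref{A3}}
Since $\omega(S)=0$ and $V(S)=\pm1$, the class $B$ is of scroll type, and Proposition~\ref{prop:Y} applies to every local system. In particular, \eqref{eq:gysin} holds over $\Z$. As $h$ takes the value $1$ on a sphere, we have $\pi_1(Y)=G$.

\smallskip
\emph{Case 1: $G$ is finite.} Then $G$ is trivial by Lemma~\ref{lem:finite}, and $\Sigma=S^2$. We have $H^2(X;\Z)=\Z h\oplus\Z F$ with $F(B)=0$. By \eqref{eq:gysin} and duality, the odd cohomology vanishes, and $h^k,h^{k-1}F$ is a basis of $H^{2k}(X;\Z)$ for $0<k<n$. Proposition~\ref{prop:scroll} gives $F^2=0$. The pairing of $H^2$ with $H^{2n-2}$ is unimodular, so $h^{n-1}F=P$ for a suitable sign of $F$. Hence
\[H^*(X;\Z)=\Z[h,F]/(F^2,\ h^n-d\,h^{n-1}F),\]
which is the cohomology ring of a projective bundle over $S^2$.

\smallskip
\emph{Case 2: $G$ is infinite.} Let $\widetilde Y$ be the universal cover of $Y$. Poincar\'e duality gives
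\begin{equation}\label{eq:PD}
H_j(\widetilde Y;\Z)\cong H^{2n+1-j}(Y;\Z[G]).
\end{equation}
By Proposition~\ref{prop:Y}, this group vanishes for $3\le j\le 2n-2$. For $j=2$ it is isomorphic to $H^0(Y;\Z[G])=0$. So $\widetilde Y$ is $(2n-2)$-connected. Consequently $Y$ and $G$ have the same homology and cohomology, with arbitrary coefficients, in degrees at most $2n-2$.

Since $2n-2\ge4$, we get $H^3(G;\cL)=0$ for all $\cL$, so $G$ has cohomological dimension at most $2$. By Proposition~\ref{prop:Y}(2), the cap product with the image of $x\cap[Y]$ in $H_2(G;\Z)$ is an isomorphism $H^j(G;\cL)\to H_{2-j}(G;\cL)$ for all $j$ and $\cL$. Thus $G$ is an orientable Poincar\'e duality group of dimension two. By the theorem of Eckmann, M\"uller and Linnell \cite{EM,EL}, such a group is the fundamental group of a closed oriented surface of positive genus. Comparing first Betti numbers, we see that this surface is $\Sigma$.

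Now $H^*(G;\Z[G])$ is a copy of $\Z$ in degree $2$. By \eqref{eq:PD}, $\widetilde Y$ has the homology of $S^{2n-1}$. It is the circle bundle with Euler class $h$ over the universal cover $\widetilde X$, which is finite-dimensional. The Gysin sequence therefore gives $H^*(\widetilde X;\Z)=\Z[h]/(h^n)$.

Let $f\colon X\to\Sigma$ be the classifying map, whose homotopy fiber is $\widetilde X$. By the Leray--Hirsch theorem, $H^*(X;\Z)$ is free over $H^*(\Sigma;\Z)$ with basis $1,\dots,h^{n-1}$. Hence there is a complex vector bundle $E\to\Sigma$ of rank $n$ with
\[h^n+f^*c_1(E)\,h^{n-1}=0 .\]
The left side is the pullback of the Euler class of $E\boxtimes\cO(1)$ under $(f,h)\colon X\to\Sigma\times\CP^\infty$. As $\dim X=2n$, this class is the only obstruction to lifting $(f,h)$ to the unit sphere bundle of $E\boxtimes\cO(1)$. That sphere bundle is $S(E)\times_{S^1}S^\infty\simeq\mathbb P(E)$.

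We obtain a map $X\to\mathbb P(E)$ which is an isomorphism on $\pi_1$ and pulls the hyperplane class back to $h$. It induces an isomorphism on the integral cohomology of the universal covers, and hence on their homology. By Whitehead's theorem it is a homotopy equivalence. \qed

\section{Proof of Theorems \ref{thm:B} and \ref{thm:C}}\label{s:BC}

We use rational coefficients in this section.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Put $\beta=\GW_{X,A}(\pt,\pt,\pt)$. The dimension formula gives $c_1(A)=2n$. We consider all line classes $B$, with arbitrary Chern number.

First, no $V_B$ is a non-zero class of degree $0$. Otherwise $c_1(B)=n+1$, and for every $D\in H^2$ equation \eqref{eq:T} gives
\[V_BD=T_B(hD)=T_B(D)h=D(B)V_Bh .\]
Then $b_2(X)=1$ and $c_1(A)=2n+2$, a contradiction.

It follows from \eqref{eq:T} that $d\,T_B(P)=V_Bh^{n-1}-P\varphi_B(h,h^{n-1})$ is a multiple of $P$. Since $\int_XT_B(P)=\GW_{X,B}(P,P,1)=0$, we get $T_B(P)=0$ for every line class.

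We compare the terms of class $A$ in the associativity relation $(P*P)*h^2=P*(P*h^2)$, where $h^2$ is the cup square. The class $A$ can only split into two line classes, so
\[\beta h^2=\sum_{B+B'=A}T_B\big(T_{B'}(h^2)\big).\]
By \eqref{eq:T}, the class $T_{B'}(h^2)$ equals $hV_{B'}$ modulo $P$, and $T_B(hV_{B'})$ equals $V_BV_{B'}$ modulo $P$. As $T_B(P)=0$ and the identity has degree $4<2n$, we obtain
\begin{equation}\label{eq:conic}
\beta h^2=\sum_{B+B'=A}V_BV_{B'} .
\end{equation}

Hence $V_BV_{B'}\ne0$ for some pair $B,B'$. Neither factor has degree $0$, so both have degree $2$, and Theorem~\ref{thm:A} applies to $B$ and to $B'$. If $b_2(X)=2$, then Proposition~\ref{prop:scroll} shows that $V_B$ and $V_{B'}$ are proportional classes of square zero, which is impossible. So $b_2(X)=1$ and $B=B'=A/2$. Finally, \eqref{eq:conic} gives $\beta=\nu^2$.
\end{proof}

\begin{lemma}\label{lem:V}
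Let $B$ be a line class with $c_1(B)=n$. If $V=0$, then $T=0$.
\end{lemma}
\begin{proof}
The map $\varphi(h,\cdot)$ vanishes in degrees below $2n-2$. In degrees $2n-2$ and $2n$ it is determined by $V$. So it vanishes on all even classes. For even $a$, equation \eqref{eq:cocycle} applied to $(h,h^k,a)$ gives $\varphi(h^{k+1},a)=h\,\varphi(h^k,a)$. By induction, $d\,T(a)=\varphi(h^n,a)=0$.

Now let $a\ne0$ be homogeneous of odd degree, so that $a^2=0$ and $\varphi(a,a)=0$. For $b$ of complementary degree, \eqref{eq:cocycle} applied to $(a,a,b)$ gives
\[\Big(\int_XT(a)b\Big)a+\Big(\int_Xab\Big)T(a)=0 .\]
Pairing with $b$, we get $(\int_Xab)(\int_XT(a)b)=0$. This is a product of two linear forms in $b$, and the first is non-zero. So $T(a)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $A\ne0$ and homogeneous classes $a,b$ with $\GW_{X,A}(\pt,a,b)\ne0$. The dimension formula reads $\deg a+\deg b=2n\,\omega(A)$, so $\omega(A)\in\{1,2\}$. If $\omega(A)=2$, then $a$ and $b$ are multiples of $P$, and Theorem~\ref{thm:C} applies. If $\omega(A)=1$, then $T_A(a)\ne0$. Lemma~\ref{lem:V} then gives $V_A\ne0$, which is the hypothesis of Theorem~\ref{thm:A}.
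\end{proof}

\section{Proof of Theorem \ref{thm:D}}\label{s:D}

Let $n=3$. Then $N=0$ and $\chi(X)=4$, and \eqref{eq:LW} gives $\int_Xc_1c_2=24$.

\begin{proposition}\label{prop:degree}
We have $d=2$.
\end{proposition}
\begin{proof}
Identify $H^*(X;\C)$ with $H^*(Q_3;\C)$ by matching the cup powers of $h$. The Poincar\'e pairing of $X$ is then $\kappa=d/2$ times that of $Q_3$. Let $\Omega^X_{g,k}$ be the cohomological field theory of $X$ at $q=1$, and $\Omega^Q_{g,k}$ that of $Q_3$ at $q=d\nu/2$. By monotonicity, both are given by finite sums.

The classes $\kappa^{1-g}\Omega^Q_{g,k}$ form a cohomological field theory with flat unit for the pairing of $X$. It is homogeneous for the same Euler field as $\Omega^X$, since $c_1=3h$ on both manifolds. By \eqref{eq:QH}, the two theories have the same three-point invariants of genus zero in each degree. As the cohomology is generated by $H^2$, the first reconstruction theorem \cite[Theorem 3.1]{KM} shows that they agree in genus zero.

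Teleman's theorem \cite[Theorem 1]{Tel} states that a homogeneous semisimple cohomological field theory with flat unit is determined by its genus zero part. Hence $\Omega^X_{g,k}=\kappa^{1-g}\Omega^Q_{g,k}$ for all $g$ and $k$.

Only constant maps contribute to the top degree part of $\Omega_{2,0}$. By \cite{GP}, their contribution is
\[\frac12\int(c_3-c_1c_2)\int_{\overline{\cM}_2}\lambda_1^3=\frac1{5760}\int(c_3-c_1c_2).\]
We have $\int(c_3-c_1c_2)=-20$ for both $X$ and $Q_3$. Therefore $\kappa=1$.
\end{proof}

\begin{proposition}\label{prop:H2}
For any $n\ge3$, if $X$ is as in \ref{A1} and $\nu=\pm1$, then $H_2(X;\Z)=\Z$.
\end{proposition}
\begin{proof}
Let $\ell$ be any prime and $D\in H^2(X;\F_\ell)$. The class $\delta D$ is a locally constant function on $U$, so it lifts to an integral class. Hence $T(D)=e_!(\delta P\cdot\delta D)$ is the reduction of a class in $H^2(X;\Z)=\Z h$. By Proposition~\ref{prop:quadric}(1), which also holds in characteristic $2$, the map $T$ is injective on $H^2(X;\F_\ell)$. So $H^2(X;\F_\ell)$ is one-dimensional for every $\ell$. As $X$ is simply connected, the claim follows from the universal coefficient theorem.
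\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
It remains to identify $X$ when $H_2(X;\Z)$ is torsion-free. In that case all the homology of $X$ is torsion-free, by Poincar\'e duality. By Wall \cite{Wal} and Jupp \cite{Jup}, a closed simply connected oriented smooth $6$-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$, the cubic form on $H^2$, the class $w_2$, and the linear form $p_1$ on $H^2$. For $X$ we have $b_3=0$, $H^2(X;\Z)=\Z h$, and
\[\int_Xh^3=2,\qquad w_2=h \bmod 2,\qquad \int_Xp_1h=\int_X(c_1^2-2c_2)h=18-16=2 .\]
These are the invariants of $Q_3$. The converse is clear, and the last assertion is Proposition~\ref{prop:H2} together with the identity $\beta=\nu^2$ from \eqref{eq:conic}.
\end{proof}

\end{document}
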